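\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\bc}{\mathbf c}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{{\rm loc}}
\newcommand{\crt}{{\rm cr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Shadowing and radiation damping in a double well]
{Exponentially long shadowing and radiation damping near symmetry breaking for the nonlinear Schr\"odinger/Gross-Pitaevskii equation}
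\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing cubic Schr\"odinger equation on the line with a symmetric double well whose eigenvalue splitting $2\tau$ is small. Marzuola and Weinstein showed that small periodic orbits of the two-mode reduction are shadowed for a time polynomial in $1/\tau$, and conjectured that they are eventually damped by radiation. We extend the shadowing to orbits of any size and to times exponential in $1/\tau$. We compute the exponent of the radiation rate explicitly and prove that it is optimal for most orbits. Finally, for all but countably many masses in the symmetry breaking regime, we prove that sufficiently small oscillations about a ground state converge to a ground state as $t\to\infty$. The Fermi golden rule, which here occurs at order at least $c/\tau$, is proved and not assumed.
\end{abstract}

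\maketitle

\section{Introduction and Outline}

Light in two parallel waveguides, or a condensate in two traps, is modeled by the nonlinear Schr\"odinger/Gross-Pitaevskii equation (NLS/GP)
\begin{equation}\label{nls}
iu_t=Hu-|u|^2u,\qquad H=-\partial_x^2+V,\qquad V(x)=V_0(x-L)+V_0(x+L).
\end{equation}
We assume that $V_0$ is real and even, and that $e^{a|x|}V_0$ is bounded for every $a$. We also assume that $-\partial_x^2+V_0$ has exactly one eigenvalue $-\kappa^2$, with normalized eigenfunction $\varphi>0$, and no zero energy resonance. Shallow Gaussian and square wells are examples. For large $L$, $H$ has eigenvalues $\Omega_0<\Omega_1$, which as in \cite{MW} we take to be the only ones. They satisfy $\Omega_j=-\kappa^2+O(\tau)$, where
\[
\tau:=\tfrac12(\Omega_1-\Omega_0)\asymp e^{-2\kappa L},
\]
and the eigenfunctions are $\psi_j=2^{-1/2}\big(\varphi(\cdot-L)+(-1)^j\varphi(\cdot+L)\big)+O_{H^1}(L\tau)$; see \cite{Ha,KKSW}. Put $\gamma=2\tau/\int\varphi^4$ and $u=\sqrt\gamma\,v$. Then
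\begin{equation}\label{v}
iv_t=Hv-f(v),\qquad f(v)=\gamma|v|^2v .
\end{equation}
At the mass $\|v\|_{L^2}^2=1+o(1)$ the symmetric ground state loses its stability to a pair of asymmetric ones \cite{KKSW}.

Projection on $\psi_0,\psi_1$ gives an integrable system with mass $N$. Marzuola and Weinstein \cite{MW} proved that its small periodic orbits about stable equilibria are shadowed by solutions of \eqref{nls}. In our units they take $|N-1|=\tau^b$ with $0<b<2/7$, and the number of periods is a small power of $1/\tau$. They conjectured that as $t\to\infty$ radiation damps the oscillation to a bound state.

Goodman, Marzuola and Weinstein \cite{GMW} reached orbits outside the separatrix, on the same time scale. Pelinovsky and Phan \cite{PP} justified a Duffing normal form on the time scale of one period, and \cite{CMMMS} treats a cubic-quintic nonlinearity. The closest result on longer times is due to Bambusi and Sacchetti \cite{BS}, for confining potentials. They construct a manifold which is almost invariant for exponentially long times, with an unspecified exponent. This covers data exponentially close to the manifold; for two-mode data their time is polynomial.

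Stated informally, our results are these.

\medskip
\noindent{\bf Theorem.} {\it
\begin{enumerate}
\item Every solution of \eqref{v} of size $O(1)$ stays near one orbit of the two-mode system for a time $e^{c/\tau}$.
\item Let a periodic orbit have its nearest complex singularity at $|\Im t|=y_*$, so that $y_*\asymp1/\tau$. The orbit persists for a time $e^{(2-o(1))\kappa^2y_*}$. For most orbits the corresponding radiation rate $e^{-(2+o(1))\kappa^2y_*}$ is exact.
\item For all but countably many masses, on both sides of the bifurcation, the stable ground states are asymptotically stable.
\end{enumerate}}
\medskip

Part (3) is the conjecture of \cite{MW} for sufficiently small oscillations. We do not prove the conjecture for large oscillations; see Section \ref{sec:concl}.

Radiation damping rests on a nonlinear Fermi golden rule \cite{SW}. At general order this is a hypothesis, as in \cite{GS,CMi,CM1}; see \cite{CM2} for orders three and four. Likewise, the exponentially small radiation of Klein-Gordon breathers is governed by a Stokes constant whose nonvanishing is a separate problem \cite{GGSZ}. Our main observation is that the bifurcation itself supplies the nonvanishing. The radiation coefficient is holomorphic in the frequency of the orbit. At frequency zero, which is the bifurcation point, it reduces to a Fourier coefficient of an elliptic function. Subharmonicity then carries the lower bound to the physical frequencies, in the spirit of Herman's bound for Lyapunov exponents \cite{He}.

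The other tools are adapted from earlier work: Neishtadt's iteration \cite{Ne,KW}, modulation about a refined profile \cite{CM1}, local smoothing \cite{Mi}, and the weighted virial estimate of Kowalczyk, Martel and Mu\~noz \cite{KMM}.

The paper is organized as follows.
\begin{enumerate}
\item Section \ref{sec:form} writes NLS/GP as a two-mode system coupled to a dispersive field.
\item Section \ref{sec:fd} describes the periodic orbits of the truncation.
\item Section \ref{sec:ansatz} constructs approximate solutions and bounds their radiation from below.
\item Section \ref{sec:main} states and proves the theorems.
\item Section \ref{sec:concl} lists what remains open. Appendix \ref{app} contains the dispersive estimates.
\end{enumerate}

\subsection{Notation}
We write $\la g_1,g_2\ra=\Re\int g_1\bar g_2$ and $z\cdot\psi=z_0\psi_0+z_1\psi_1$. The projection on the span of $\psi_0,\psi_1$ is $P_d$, and $P_c=1-P_d$. Constants $c,C$ do not depend on $L$ unless we say so, and $L$ is always large. Put
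\[
d(x)=(|x|-L)_+,\qquad \|g\|_{Y_a}=\|e^{ad}g\|_{H^1}.
\]
Multiplication maps $Y_a\times Y_{a'}$ to $Y_{a+a'}$. For $a<\kappa$ the $\psi_j$ are bounded in $Y_a$. If moreover $a<a'$, then $(H-\lambda)^{-1}P_c$ is bounded on $Y_a$, uniformly in $L$ and in $\Re\lambda\le-a'^2$. Both facts follow from the resolvent identity with $-\partial_x^2$, since $V:L^2\to e^{-ad}L^2$ is uniformly bounded.

\section{Formulation of NLS/GP as a coupled system}\label{sec:form}

Fix $0<a\le\kappa/4$ and write $\|w\|_\loc=\|e^{-ad}w\|_{L^2}$. Let $\mathcal D\subset\C^2$ be bounded, open and phase invariant. Consider a map and a vector field on $\mathcal D$,
\[
\Psi(z)=z\cdot\psi+h(z)\quad(h=P_ch),\qquad X'(z),
\]
both commuting with phase rotation. Their residual is $\cR'=H\Psi-f(\Psi)-i\,d\Psi\,X'$. Assume
\begin{equation}\label{hyp}
\|h\|_{C^3(\mathcal D;Y_{3a})}\le C\tau,\qquad\|\cR'\|_{C^2(\mathcal D;Y_{3a})}\le\rho\le\tau .
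\end{equation}

Let $\cE(v)=\frac12\la Hv,v\ra-\frac\gamma4\int|v|^4$, and let $\partial_\alpha$ denote the four real coordinate derivatives. There is a unique vector field $X$ whose residual $\cR$ is orthogonal to every $\partial_\alpha\Psi$. It is the Hamiltonian field of $\cE(\Psi)$, it conserves $\cE(\Psi)$ and $\|\Psi\|_{L^2}^2$, and $X-X'$ and $\cR$ are $O(\rho)$ in $C^2$.

If $\|v\|_{H^1}\le C$ and the amplitudes of $P_dv$ lie well inside $\mathcal D$, a contraction argument gives
\begin{equation}\label{dec}
v=\Psi(z)+w,\qquad\la iw,\partial_\alpha\Psi(z)\ra=0 .
\end{equation}
For a solution of \eqref{v},
\begin{equation}\label{weq}
iw_t=Hw-f(w)+S,\qquad S=\cR-i\,d\Psi(\dot z-X)-\big[f(\Psi+w)-f(\Psi)-f(w)\big].
\end{equation}
Pair this with $\partial_\alpha\Psi$. Use the time derivative of \eqref{dec} and the $\partial_\alpha$ derivative of the definition of $\cR$. The result is
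\begin{equation}\label{mod}
\sum_\beta\big(\la i\partial_\beta\Psi,\partial_\alpha\Psi\ra-\la iw,\partial_\alpha\partial_\beta\Psi\ra\big)(\dot z-X)^\beta=\la w,\partial_\alpha\cR\ra+O(\tau\|w\|_\loc^2).
\end{equation}

\begin{prop}\label{prop:mod}
Assume \eqref{hyp}, and that \eqref{dec} holds on $[0,T]$ with $\eta=\sup\|w\|_{H^1}\le C$. Then
\begin{gather*}
\eta^2\le C\big(\|w(0)\|_{H^1}^2+\tau^{-1}\rho^2(1+T)\big),\\
\int_0^T|\dot z-X|\,dt\le L^C\tau\eta^2+C\tau^{-1}\rho^2T .
\end{gather*}
Moreover the quantity $\cQ$ of Lemma \ref{lem:disp} is at most $L^C(\eta+\rho\sqrt T)$.
\end{prop}

\begin{proof}
By \eqref{dec} and \eqref{mod},
\begin{equation}\label{mod2}
\|P_dw\|_{L^2}\le C\tau\|w\|_\loc,\qquad|\dot z-X|\le C(\rho\|w\|_\loc+\tau\|w\|_\loc^2).
\end{equation}
Hence $\|e^{2ad}S\|_{L^2}\le C(\rho+\tau\|w\|_\loc)$. With $\ell^2=\int_0^T\|w\|_\loc^2\,dt$, this gives $\cQ\le C\eta+L^C(\rho\sqrt T+\tau\ell)$. Lemma \ref{lem:disp} with $B=B_0$ gives $\ell\le L^C\cQ$. So $\ell$ and $\cQ$ are at most $L^C(\eta+\rho\sqrt T)$, and \eqref{mod2} gives the second estimate.

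Let $\mathcal G=\cE-\frac12\Omega_0\|\cdot\|_{L^2}^2$. Since $i\Psi$ is a tangent vector, $\la\Psi,w\ra=0$, and so
\[
\mathcal G(v)=\mathcal G(\Psi)+\la\cR,w\ra+\tfrac12\la(H-\Omega_0)w,w\ra+O(\tau\|w\|_{H^1}^2).
\]
The quadratic form is coercive by \eqref{mod2}. The left side is conserved, and $\mathcal G(\Psi)$ changes by at most $C\tau\int|\dot z-X|$. The first estimate follows.
\end{proof}

\section{Phase space of the finite dimensional truncation}\label{sec:fd}

Insert $v=e^{-i\Omega_0t}\bc(\tau t)\cdot\psi$ in \eqref{v} and project. Up to $O(L\tau)$ we get, in the slow time $\tau t$,
\begin{equation}\label{dimer}
i\dot c_0=-Nc_0-\sigma c_1,\qquad i\dot c_1=(2-N)c_1-\sigma c_0,
\end{equation}
where $N=|c_0|^2+|c_1|^2$ and $\sigma=2\Re\bar c_0c_1$. Both $N$ and $\cI=|c_0|^2-|c_1|^2+\sigma^2/2$ are conserved, and
\begin{equation}\label{duff}
\dot\sigma=4\Im\bar c_0c_1,\qquad\ddot\sigma=4(\cI-1)\sigma-2\sigma^3,\qquad\dot\sigma^2=4(N^2-\cI^2)+4(\cI-1)\sigma^2-\sigma^4 .
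\end{equation}
The triple $(\sigma,\dot\sigma,\cI)$ determines $\bc$ up to a phase.

The nonconstant periodic solutions of \eqref{duff} are rescaled Jacobi functions $\pm{\rm dn}$ and ${\rm cn}$. Up to reflection and translation they are $\sigma=\mu\sigma_q(\phi)$, with $\phi=\mu\tau t$, $\mu>0$, $0<q<1$, and
\begin{equation}\label{sq}
\sigma_q=\sum_{j\in\mathbb Z}\frac{q^{|j|}e^{-ij\phi}}{1+q^{2|j|}}\quad\text{(self-trapped)},\qquad
\sigma_q=\sum_{j\ \rm odd}\frac{2q^{|j|}e^{-ij\phi}}{1+q^{2|j|}}\quad\text{(tunneling)}.
\end{equation}
The poles nearest the real axis are at $|\Im t|=y_*=\log(1/q)/(\tau\mu)$. In each family $(\mu,q)\mapsto(N,\cI)$ is a local diffeomorphism, because the two roots in $\sigma^2$ of the quartic in \eqref{duff} are distinct. As $\mu\to0$ with $q$ fixed, the orbit shrinks to the bifurcation point $\bc=(1,0)$.

For $U=\sum U_je^{-ij\phi}$ put $[U]_j=U_j$ and $U^*(\phi)=U(-\phi)$. If the $U_j$ are real, then $U^*=\bar U$. In what follows we replace $\bar U$ by $U^*$, which makes the equations holomorphic. The orbits are then $e^{-iE\tau t}\bc(\phi)$, where
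\begin{equation}\label{per}
\begin{gathered}
i\mu c_0'+(E+N)c_0+\sigma c_1=0,\qquad i\mu c_1'+(E+N-2)c_1+\sigma c_0=0,\\
[\sigma]_1=\mu[\sigma_q]_1 .
\end{gathered}
\end{equation}
To include $\mu=0$, substitute
\begin{equation}\label{scale}
c_0=1+i\mu\vartheta+\mu^2\mathsf a,\qquad c_1=\mu p+i\mu^2\mathsf b,\qquad E=-1+\mu^2\mathsf e,
\end{equation}
with $p,\mathsf a$ even and $\vartheta,\mathsf b$ odd in $\phi$. Divide the even and odd parts of the first equation by $\mu^2$ and $\mu^3$, those of the second by $\mu^3$ and $\mu^2$, and the normalization by $\mu$. We obtain a first order system, solved for the derivatives and polynomial in all variables including $\mu$. We call it the \emph{scaled system}. Let $\ell^1_r$ be the algebra with norm $\sum r^{-|j|}|U_j|$.

\begin{lem}\label{lem:dimer}
Fix a family, $q\in(0,1)$ and $\mu_+>0$. There is a complex neighborhood $\cO$ of $[0,\mu_+]$ on which the scaled system has a holomorphic solution with $\sigma=\mu\sigma_q$. For every $r\in(q,1]$ this solution lies in $\ell^1_r$. The linearization in $(p,\vartheta,\mathsf a,\mathsf b,\mathsf e)$ is invertible, from functions with derivative in $\ell^1_r$ to $\ell^1_r$.
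\end{lem}

\begin{proof}
For $\mu>0$ the solution is the orbit above, with $E$ chosen continuously. For $\mu=0$ we have $2p=\sigma_q$, and the other unknowns follow by quadrature. The linearization is a compact perturbation of $\partial_\phi$, with one added unknown and one added condition, so its index is zero.

We show that it is injective for $\mu\in[0,\mu_+]$. The quantities $\tilde\sigma=\sigma/\mu$ and $\beta=4(\cI-1)/\mu^2$ are polynomials in the scaled variables, and
\begin{equation}\label{duff2}
\tilde\sigma''=\beta\tilde\sigma-2\tilde\sigma^3,\qquad\beta'=0
\end{equation}
holds also at $\mu=0$. With $\beta$ free, the even solutions of \eqref{duff2} near $\sigma_q$ form the two-parameter family $\nu\sigma_{q'}(\nu\phi)$. A kernel element is tangent to this family. Periodicity fixes $\nu$, and the normalization fixes $q'$, since $q/(1+q^2)$ has positive derivative. Thus $\tilde\sigma$ and $\beta$ do not vary, and the kernel element is a variation of phase; at $\mu=0$ this is a variation of $\vartheta$. The derivative of this phase is a nonzero multiple of the variation of $\mathsf e$. The phase is odd and periodic, so both vanish.

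The implicit function theorem in $\ell^1_1$ gives $\cO$, and $\sigma=\mu\sigma_q$ persists by analyticity. For $\mu\ne0$, \eqref{per} is then a linear equation with coefficients analytic in $|\Im\phi|<\log(1/q)$. So the solution lies in every $\ell^1_r$, and the maximum principle extends this to $\mu=0$. The linearization in $\ell^1_r$ is still injective of index zero.
\end{proof}

\section{An Ansatz for the Coupled System}\label{sec:ansatz}

\subsection{A slow manifold}

\begin{lem}\label{lem:slow}
On any fixed ball $\mathcal D$, \eqref{hyp} can be satisfied with $a=\kappa/4$ and $\rho=e^{-c/\tau}$. In the rotating frame and the slow time, $X'$ is within $CL\tau$ of \eqref{dimer}.
\end{lem}

\begin{proof}
Treat $z$ and $\bar z$ as independent complex variables in a larger ball. Let $h_0=0$, $\Psi_l=z\cdot\psi+h_l$, and
\[
i(X_l)_j=(\Omega_j-\Omega_0)z_j-\int f(\Psi_l)\psi_j,\qquad
h_{l+1}=(H-\Omega_0)^{-1}P_c\big[f(\Psi_l)+i\,dh_l\,X_l\big].
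\]
Shrink the ball by $K\tau$ at each step. While $\|h_l\|\le C\tau$ in $Y_{3a}$, we have $X_l=O(\tau)$. Cauchy's estimate bounds the change of the bracket from step $l-1$ to step $l$ by $C(\tau+K^{-1})\|h_l-h_{l-1}\|$. For large $K$ the differences therefore halve at each step, and $\|h_l\|\le C\tau$ persists. Stop at $l\asymp1/(K\tau)$ and put $X'=-i\Omega_0z+X_l$. The residual is $(H-\Omega_0)(h_l-h_{l+1})$, which is a difference of two consecutive projected brackets.
\end{proof}

\subsection{Periodic profiles}
The function $e^{-i\Omega t}U(\omega t)$, with $\omega=\tau\mu$ and real $U_j$, solves \eqref{v} if
\begin{equation}\label{prof}
(H-\lambda_j)U_j=[f(U)]_j,\qquad\lambda_j=\Omega+j\omega,\qquad f(U)=\gamma U^2U^* .
\end{equation}
Let $(G_m)$ be the problem of solving \eqref{prof} for $|j|\le m$, with $U_j=0$ for $|j|>m$. We normalize the amplitudes of $P_dU$ as in \eqref{per}.

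Let $\Psi_\crt$ be the symmetric state at the bifurcation, with frequency $\Omega_\crt$, and put $L_\pm=H-\Omega_\crt-(2\pm1)\gamma\Psi_\crt^2$. By Lyapunov-Schmidt reduction \cite{KKSW},
\[
L_-\Psi_\crt=0,\quad L_+\xi=0,\quad P_d\Psi_\crt=A\psi_0,\quad P_d\xi=\psi_1,
\]
where $\xi$ is odd, $A=1+O(L\tau)$, and $\Omega_\crt=\Omega_0-\tau+O(L\tau^2)$.

\begin{prop}\label{prop:gal}
Keep the notation of Lemma \ref{lem:dimer}. Fix $r\in(q,1)$ and $0\le a<a'<\kappa$, and let $m\asymp1/\tau$. For $\mu\in\cO$ with $m\tau|\mu|\le\kappa^2-a'^2$, the problem $(G_m)$ has a solution $(U^{[m]},\Omega^{[m]})$. It is holomorphic in $\mu$ and locally in $q$, real for real parameters, and independent of $r$ and $a$. In $\ell^1_r(Y_a)$,
\[
U^{[m]}=\bc\cdot\psi+O(L\tau),\qquad P_cU^{[m]}=O(\tau),
\]
and $\Omega^{[m]}=\Omega_0+\tau E+O(L\tau^2)$. For $m<m'$ and $|\mu|\ge c$, the solutions of $(G_m)$ and $(G_{m'})$ differ by at most $\tau^{-C}r^m$ in $\ell^1_1(Y_a)\times\C$.
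\end{prop}

\begin{proof}
Solve the $P_c$ part by contraction in $\ell^1_r(Y_a)$. What remains is the projection of \eqref{per} on $|j|\le m$, plus a holomorphic term of size $O(L\tau)$. Use \eqref{scale} with $c_0=A+i\mu A\vartheta+\mu^2\mathsf a$ and $\Omega=\Omega_\crt+\tau\mu^2\mathsf e$.

The exact equations are divisible by the same powers of $\mu$ as before. Indeed, they vanish at order $\mu^0$ because $\Psi_\crt$ is stationary, and at order $\mu^1$ because $L_+\xi=L_-\Psi_\crt=0$. In the scaled variables, the symmetry $(U,\omega)\mapsto(U^*(-x),-\omega)$ is simply $\mu\mapsto-\mu$. It shows that the two equations to be divided by $\mu^3$ are odd in $\mu$. By the maximum principle on a fixed disc about $0$, the divided equations still differ from the projected scaled system by $O(L\tau)$.

The projection commutes with $\partial_\phi$, and the rest of the linearization is compact. So the projected linearizations are uniformly invertible for large $m$, and the implicit function theorem applies. Finally, the truncation of $U^{[m']}$ solves $(G_m)$ up to $\tau^{-C}r^m$. The last claim is therefore the stability of this solution in the norm with $r=1$.
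\end{proof}

We need the exact equation at $\mu=0$, not only its limit as $L\to\infty$; compare \cite{PP}.

\begin{lem}\label{lem:duff}
Suppose that $U=\Psi_\crt+\mu(p\xi+i\vartheta\Psi_\crt)+\cdots$ and $\Omega=\Omega_\crt+\tau\mu^2\mathsf e$ solve \eqref{prof} modulo $\mu^4$. Then $\Delta=\mathsf e-\vartheta'$ satisfies
\begin{equation}\label{red}
p''=\alpha_1\Delta p+\alpha_2p^3,\qquad(\Delta+\alpha_3p^2)'=0,
\end{equation}
with constants $(\alpha_1,\alpha_2,\alpha_3)=(-4,-16,2)+O(L\tau)$.
\end{lem}

\begin{proof}
Write $U=e^{i\mu\vartheta}(P+iQ)$, with $P=\Psi_\crt+\mu p\xi+\mu^2P_2+\cdots$ even in $\phi$ and $Q=\mu^2Q_2+\cdots$ odd in $\phi$. The orders $\mu^2$ and $\mu^3$ read
\begin{align*}
L_+P_2&=\tau\Delta\Psi_\crt+3\gamma\Psi_\crt\xi^2p^2,& L_-Q_2&=\tau p'\xi,\\
L_+P_3&=\tau\Delta p\xi-\tau Q_2'+6\gamma\Psi_\crt\xi pP_2+\gamma\xi^3p^3,& L_-Q_3&=\tau P_2'+2\gamma\Psi_\crt\xi pQ_2 .
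\end{align*}
Pair the second line with $\xi$ and $\Psi_\crt$. The kernel components of $P_2,Q_2$ drop out by parity in $x$, and we get equations of the form \eqref{red}. Up to $O(L\tau)$ we have $P_2=-\frac12(\Delta+3p^2)\psi_0$ and $Q_2=\frac12p'\psi_1$, which gives the constants.
\end{proof}

Thus $p''=\beta p-\alpha p^3$, with a constant $\beta$ and with $\alpha=\alpha_1\alpha_3-\alpha_2=8+O(L\tau)$.

Let $\Phi_{\rm o}(x,\lambda)$ and $\Phi_{\rm e}(x,\lambda)$ be the odd and even solutions of $H\Phi=\lambda\Phi$, with $\Phi_{\rm o}'(0)=\Phi_{\rm e}(0)=1$. They are entire in $\lambda$. They are bounded for real $\lambda\ge c$, and are $O(e^{1.06\kappa|x|})$ if $\Re\sqrt{-\lambda}\le1.05\kappa$. We claim that
\begin{equation}\label{pos}
\int\Phi_{\rm o}(x,\Omega_\crt)\Psi_\crt^2\,\xi\,dx\ge c,\qquad\int\Phi_{\rm e}(x,\Omega_\crt)\Psi_\crt^3\,dx>0 .
\end{equation}
For $x>0$ we have $\Psi_\crt>0$, and also $\xi>0$, since $\xi$ is the lowest odd eigenfunction of $L_+$. As $\Omega_\crt<\Omega_0$, Sturm comparison gives $\Phi_{\rm e}>0$ and $\Phi_{\rm o}\ge\psi_1/\psi_1'(0)$ there. So both integrands are nonnegative, and the first is at least $c$ on $[L,L+1]$.

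\subsection{The radiation coefficient}\label{sec:rad}
Fix a family and an orbit $(\mu_*,q)$, and let $0<\epsilon_1<10^{-3}$. Put
\[
n_*=\frac{\kappa^2}{\tau\mu_*},\qquad\delta=q^{n_*},\qquad r=q^{1-\epsilon_1},\qquad I=\{\mu:|\mu/\mu_*-1|\le\epsilon_1\}.
\]
Choose an odd integer $n=(1+2\epsilon_1)n_*+O(1)$. The $n$th harmonic then lies in the continuous spectrum for $\mu\in I$. We write $A_1\lessapprox A_2$ if $A_1\le\delta^{-C\epsilon_1}A_2$ for large $L$, with an absolute constant $C$. This absorbs all powers of $\tau$.

Take $\mu_+=1.01\mu_*$. Fix $\mu_1\le\mu_*/25$ so small that the closure of
\[
\cO_+=\big(\{|\mu|<\mu_1\}\cup\{0<\Re\mu<\mu_+,\ 0<\Im\mu<\mu_1/2\}\big)\setminus\{|\mu|\le\mu_1/4\}
\]
lies in $\cO$, together with the removed disc. Note that $I\subset\partial\cO_+$.

Apply Proposition \ref{prop:gal} with $m_0=\lfloor0.6n\rfloor$ and $a=0.55\kappa$. Let $U^\flat$ be the part $|j|\le0.55n$ of $U^{[m_0]}$, and let $\lambda_j=\Omega^{[m_0]}+j\omega$. On the band $\mathbb J=\{0.55n<|j|\le2n\}$ consider the linear system
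\begin{equation}\label{band}
W_j=G(\lambda_j)\big[f(U^\flat)+f'(U^\flat)W\big]_j,\qquad f'(U)W=\gamma(2UU^*W+U^2W^*).
\end{equation}
Here $G(\lambda)=(H-\lambda)^{-1}$, continued to $\lambda\ge0$ from above.

For $\mu\in\overline{\cO_+}$ and $j\in\mathbb J$, the point $\lambda_j$ stays at distance $\ge c$ from $\Omega_0,\Omega_1$. Also either $\Re\lambda_j\le-\kappa^2/2$ or $\Im\lambda_j\ge0$. The latter holds for $j>0$ and $\Im\mu\ge0$ because $\Omega^{[m_0]}$ is real on the real axis, with derivative $O(\tau)$. Put
\[
\tn W=\sum_{j\in\mathbb J}r^{||j|-n|}\|\la x\ra^{-2}W_j\|_{L^\infty},\qquad\tn K_1=\sum_{j\in\mathbb J}r^{||j|-n|}\|K_j\|_{L^1}.
\]
The weight changes by at most $r^{-|l|}$ when $j$ is shifted by $l$. So by Lemma \ref{lem:res}, \eqref{band} is a contraction with constant $L^C\tau$. Its solution satisfies $\tn W\le L^Cr^n$. If $Z$ solves \eqref{band} with $K_j$ added to the bracket, then
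\begin{equation}\label{stab}
\tn{Z-W}\le L^C\tn K_1 .
\end{equation}

Define the \emph{radiation coefficient}
\[
F(\mu)=\int\Phi_{\rm o}(x,\lambda_n)\big[f(U^\flat)+f'(U^\flat)W\big]_n\,dx .
\]
The integral converges because every term contains two factors $U^\flat$, whose product decays at the rate $1.1\kappa$. The function $F$ is holomorphic in $\cO_+$ and continuous on the closure.

\begin{prop}\label{prop:F}
The measure of $\{\mu\in I:|F(\mu)|<\delta^{1+4\epsilon_1}\}$ tends to $0$ as $L\to\infty$.
\end{prop}

\begin{proof}
The bound $|F|\le\tau^{-C}r^n$ holds with $r$ replaced by any number in $(q,1)$, and $F$ does not depend on that choice. So the subharmonic function $\mathfrak h=n^{-1}\log|F|-\log q$ satisfies $\mathfrak h\le o(1)$ on $\overline{\cO_+}$. We find one point where $\mathfrak h\ge-o(1)$.

On $|\mu|\le\mu_1$ the solution $\tilde U=U^{[2n]}$ exists in $\ell^1_r(Y_{0.55\kappa})$. Let $\tilde\lambda_n=\Omega^{[2n]}+n\omega$ and
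\[
\tilde F(\mu)=\int\Phi_{\rm o}(x,\tilde\lambda_n)[f(\tilde U)]_n\,dx .
\]
This is holomorphic in the whole disc, and parity in $x$ gives
\begin{equation}\label{Fprime}
\tilde F'(0)=3\gamma\,p_n\int\Phi_{\rm o}(x,\Omega_\crt)\Psi_\crt^2\,\xi\,dx .
\end{equation}
The residual of $\tilde U$ in \eqref{prof} is at most $\tau^{-C}r^{2n}$ on the disc, together with its first few $\phi$ derivatives. By Cauchy's estimate, the computation of Lemma \ref{lem:duff} holds up to an error $\tau^{-C}r^{2n}$. Now $2p$ is close to $\sigma_q$, which is a nondegenerate solution of \eqref{duff2} with prescribed first coefficient. Hence
\[
\sqrt{\alpha/2}\;p=\sigma_{q'}+O(\tau^{-C}r^{2n}),\qquad q'=q+o(1).
\]
Since $n$ is odd, \eqref{sq} gives $|p_n|\ge q^ne^{-o(n)}$. By \eqref{pos}, \eqref{Fprime} and Cauchy's estimate, there is a point $\mu'$ with $|\mu'|=\mu_1/2$ and $|\tilde F(\mu')|\ge q^ne^{-o(n)}$.

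At $\mu'$ we compare $\tilde F$ with $F$. The part $|j|\le0.55n$ of $\tilde U$ differs from $U^\flat$ by $\tau^{-C}r^{0.6n}$ in $\ell^1_1$, hence by $\tau^{-C}r^{0.05n}$ in $\ell^1_r$. The two values of $\Omega$ differ by $\tau^{-C}r^{0.6n}$. Terms of $f(\tilde U)$ with two factors from the band are $O(r^{1.1n})$. So the band part of $\tilde U$ solves \eqref{band} with $\tn K_1\le\tau^{-C}r^{1.05n}$. The cubic error terms obey the same bound with decay rate $1.1\kappa$. By \eqref{stab},
\[
|F(\mu')-\tilde F(\mu')|\le\tau^{-C}r^{1.05n}\le q^{1.04n}.
\]
Thus $\mathfrak h(\mu')\ge-o(1)$.

The harmonic measure of $\cO_+$, seen from any point of $|\mu|=\mu_1/2$, has density at least $c$ on $I$. The sub-mean inequality at $\mu'$ therefore gives $\int_I|\mathfrak h|\,d\mu\to0$. Since $q^n\ge\delta^{1+3\epsilon_1}$, the claim follows.
\end{proof}

\subsection{Small oscillations}\label{sec:small}
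Substitute $U_j=q^{|j|}u_j$ in $(G_m)$ and divide the normalization by $q$. The equations become holomorphic in $q^2$, and at $q=0$ they are triangular. The function $u_0=\Psi_\mu$ is stationary, and for $j\ge1$
\begin{equation}\label{block}
(\cL-j\omega)\begin{pmatrix}u_j\\u_{-j}\end{pmatrix}=\begin{pmatrix}\mathcal N_j\\-\mathcal N_{-j}\end{pmatrix},\quad
\cL=\begin{pmatrix}H-\Omega-2\gamma\Psi_\mu^2&-\gamma\Psi_\mu^2\\\gamma\Psi_\mu^2&-H+\Omega+2\gamma\Psi_\mu^2\end{pmatrix}.
\end{equation}
Here $\mathcal N_{\pm j}$ is a sum of products $u_{j_1}u_{j_2}u_{j_3}$ with $\sum|j_i|=j$ and all $|j_i|<j$.

Fix $\mu_+$, with $\mu_+<2$ in the tunneling family. For $q=0$ and $m=1$, equation \eqref{duff2} becomes $\beta s=2s^3$, $\beta-6s^2=-1$ for $s=[\tilde\sigma]_0$. The roots $s=0$ and $s=\frac12$ are nondegenerate. So the proofs of Lemma \ref{lem:dimer} and Proposition \ref{prop:gal} apply to this finite system. They give $\Psi_\mu$, $\Omega(\mu)$ and $u_{\pm1}$, holomorphic near $[0,\mu_+]$, with invertible Jacobian and $\Omega'(\mu)=O(\tau)$.

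The mass of $\Psi_\mu$ is holomorphic in $\mu^2$. It is within $O(L\tau)$ of $1-\mu^2/4$ in the tunneling family and of $(1+\mu^2/4)^{1/2}$ in the self-trapped family, so it is strictly monotone. These are the symmetric ground states below the bifurcation and the asymmetric ones above it.

Let $\mu>0$. The operator $\cL$ is an $O(\tau)$ perturbation of ${\rm diag}(H-\Omega_0,\Omega_0-H)$. So its spectral subspace $\mathcal T$ for $|\lambda|\le\frac34\kappa^2$ has dimension four, and is $O(\tau)$ close to the range of $P_d$ in $Y_{\kappa/2}$. It is exhausted by the generalized null vectors coming from $i\Psi_\mu,\partial_\mu\Psi_\mu$ and by the eigenvalues $\pm\omega$. Hence \eqref{block} is uniquely solvable for $j\ge2$ with $j\omega\le\kappa^2/2$. For larger $j$ it is uniquely solvable by a Neumann series, using $G(\lambda_{\pm j})$ and Lemma \ref{lem:res}. The solution decays exponentially as long as $\lambda_j<0$.

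For $n\ge c/\tau$ and $\lambda_{n-1}<0$ define
\[
F_n(\mu)=\int\Phi(x,\lambda_n)\big(\gamma\Psi_\mu^2(2u_n+u_{-n})+\mathcal N_n\big)dx .
\]
We take $\Phi=\Phi_{\rm e}$ if the family is tunneling and $n$ is even, and $\Phi=\Phi_{\rm o}$ otherwise. Each product has two factors with $|j|\le n/2$. These lie in $Y_{0.55\kappa}$, so the integral converges.

\begin{prop}[Fermi golden rule]\label{prop:fgr}
For each large $L$ and all $\mu\in[0,\mu_+]$ outside a countable closed set, there is an $n$ with $\lambda_{n-1}<0<\lambda_n$ and $F_n(\mu)\ne0$.
\end{prop}

\begin{proof}
Only $n\ge c/\tau$ can occur, and then $\lambda_{n-1}$ and $\lambda_n$ increase strictly with $\mu$. Fix $L$ and $n$.

First consider $\mu$ near $0$. At $\mu=0$ the scaled equations are equivalent to \eqref{red}, once $\mathsf a$ and $\mathsf b$ are eliminated. At $q=0$, the $j$th diagonal block of \eqref{red} reduces to multiplication of $p_j$ by $1-j^2$. So the implicit function theorem shows that $u_j$, $|j|\le n$, are holomorphic at $\mu=0$, with leading coefficients solving \eqref{red}. Letting $q\to0$ in \eqref{sq}, we find $p_j=C_1C_2^{|j|}$ with $C_1,C_2>0$. This holds for all $j$ in the self-trapped family. In the tunneling family it holds for odd $j$, and $p_j=0$ for even $j$.

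If $p_n\ne0$, then $F_n'(0)$ is given by \eqref{Fprime}. Otherwise $F_n'(0)=i\gamma\vartheta_n\int\Phi_{\rm e}\Psi_\crt^3$. By \eqref{red}, $\vartheta_n$ is then a nonzero multiple of $\sum_{l=0}^np_lp_{n-l}>0$. In both cases $F_n'(0)\ne0$, by \eqref{pos}.

The function $F_n$ is holomorphic near the real interval on which $\lambda_n<0$. It continues through the upper half plane around the point $\lambda_n=0$. It is also holomorphic near the interval $\lambda_{n-1}<0<\lambda_n$, since the kernel of $G(\lambda)$ continues across $\lambda>0$ and acts on exponentially decaying functions. So its zeros in that interval are isolated. The exceptional set consists of these zeros, the points where some $\lambda_n$ vanishes, and $0$.
\end{proof}

\section{Main Results}\label{sec:main}

\subsection{Statement of the theorems}
For a solution of \eqref{v}, let $N(t)$ and $\cI(t)$ be computed from the amplitudes of $P_dv(t)$.

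\begin{thm}\label{thm1}
For each $M$ there are $c,C>0$ such that the following holds for large $L$.
\begin{enumerate}
\item[(a)] Every solution with $\|v(0)\|_{H^1}\le M$ satisfies, for $|t|\le e^{c/\tau}$,
\begin{gather*}
|N(t)-N(0)|+|\cI(t)-\cI(0)|\le L^C\tau,\\
\|P_cv(t)\|_{H^1}\le C(\|P_cv(0)\|_{H^1}+\tau).
\end{gather*}
\item[(b)] Let $\Psi$ and $X$ be the manifold and Hamiltonian field given by Lemma \ref{lem:slow} and Section \ref{sec:form}. Let $z_*(t)$ be an orbit of $X$ in $|z|\le M$ which, modulo phase, is nonconstant and has period at most $c\tau^{-2}$. Then the solution with $v(0)=\Psi(z_*(0))$ satisfies
\[
\|v(t)-\Psi(z_*(t))\|_{H^1}\le e^{-c/\tau}\qquad\text{for }|t|\le e^{c/\tau}.
\]
\end{enumerate}
\end{thm}

\begin{rem}
The constants are uniform up to the bifurcation point and the separatrix. The data of \cite{MW,GMW} have $P_cv(0)=0$, and their periods are $O(\tau^{-8/7})$. In their range the values of $N^2-\cI^2$ on the separatrix and at the asymmetric equilibria differ by at least $c\tau^{4/7}$, which is much larger than the error in (a).
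\end{rem}

\begin{thm}\label{thm2}
Fix a periodic orbit $(\mu_*,q)$ of \eqref{dimer}, in either family, and put
\[
\delta=\exp\Big(-\frac{\kappa^2\log(1/q)}{\tau\mu_*}\Big)=e^{-\kappa^2y_*}.
\]
For $0<\epsilon<1/10$ there is an interval $I$ centered at $\mu_*$ with the following property. For large $L$ there are tori $\T_\mu\subset H^1$, $\mu\in I$, within $CL\tau$ of $\{e^{-i\theta}\bc(\phi;\mu,q)\cdot\psi\}$, such that:
\begin{enumerate}
\item[(a)] If $v(0)\in\T_\mu$, then for some real constants $\theta_0,\phi_0,\Omega$,
\begin{align*}
{\rm dist}_{H^1}(v(t),\T_\mu)&\le\delta^{1-\epsilon}(1+|t|)^{1/2},&&|t|\le\delta^{-2+3\epsilon},\\
\|v(t)-e^{-i(\theta_0+\Omega t)}\bc(\phi_0+\tau\mu t)\cdot\psi\|_{H^1}&\le CL\tau,&&|t|\le\delta^{-1+\epsilon}.
\end{align*}
\item[(b)] If $\|v(0)\|_{H^1}\le M$ and the amplitudes of $P_dv(0)$ lie on the orbit $(\mu_*,q)$, then Theorem \ref{thm1}(a) holds for $|t|\le\delta^{-2+\epsilon}$.
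\item[(c)] For all $\mu\in I$ outside a set whose measure tends to $0$ as $L\to\infty$, \emph{every} solution satisfies
\[
\sup_{0\le t\le T}{\rm dist}_{H^1}(v(t),\T_\mu)\ge\delta^{1+\epsilon}\,T^{1/2}\qquad\text{for }\delta^{-\epsilon}\le T\le\delta^{-2}.
\]
\end{enumerate}
\end{thm}

So the exponent in the first estimate of (a) cannot be improved on any interval of frequencies.

\begin{thm}\label{thm3}
Fix $M>1$ and let $L$ be large. There is a countable closed set $\mathcal Z\subset[1/M,M]$, containing the critical mass, with the following property. Let $\Psi_*$ be a ground state with mass in $[1/M,M]\setminus\mathcal Z$, symmetric below the critical mass and asymmetric above it. There is $\eta_0>0$, depending on $L$ and $\Psi_*$, such that if $\|v(0)-\Psi_*\|_{H^1}\le\eta_0$, then
\[
e^{i\theta(t)}v(t)\longrightarrow\Psi_\infty\qquad\text{locally uniformly as }t\to\infty,
\]
for a real function $\theta$ and a ground state $\Psi_\infty$ near $\Psi_*$ on the same branch.
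\end{thm}

By time reversal it suffices to consider $t\ge0$ in the proofs.

\subsection{Proof of Theorem \ref{thm1}}
The conservation laws bound $\|v(t)\|_{H^1}$ for all $t$, so \eqref{dec} always holds on a large enough ball. The amplitudes of $P_dv$ are $z+O(\tau)$. The field $X$ conserves the two functions
\begin{equation}\label{inv}
\|\Psi\|_{L^2}^2=N(z)+O(\tau^2),\qquad2\tau^{-1}\mathcal G(\Psi)=N-\tfrac12N^2-\cI+O(L\tau),
\end{equation}
whose gradients are bounded. Proposition \ref{prop:mod} with $\rho=e^{-c/\tau}$ now gives (a).

For (b), let $T_p$ be the period, and let $\mathsf M$ be the linearized flow over one period, composed with the phase rotation that closes the orbit. It fixes the independent vectors $X(z_*(0))$ and $iz_*(0)$. It also preserves the differentials of mass and energy, whose common kernel these vectors span. So $(\mathsf M-1)^2=0$. With Gronwall's inequality on one period, the linearized flow from time $s$ to time $t$ has norm at most $K(1+|t-s|)$, where $K=Ce^{C\tau T_p}$. If $c$ is small, then $K\le\rho^{-1/10}$.

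Since $w(0)=0$, Proposition \ref{prop:mod} and Duhamel's formula show that $D=\sup_{[0,T]}|z-z_*|$ satisfies
\[
D\le CK(1+T)^2(\tau^{-1}\rho^2+D^2).
\]
For $T\le\rho^{-1/10}$, continuity gives $D\le\rho$. Proposition \ref{prop:mod} also gives $\|w\|_{H^1}\le\rho^{1/2}$. \qed

\subsection{Proof of Theorem \ref{thm2}}
Use the notation of Section \ref{sec:rad}, with $\epsilon_1$ a small absolute multiple of $\epsilon$. Let $m_1=\lfloor(1-2\epsilon_1)n_*\rfloor$ and $U=U^{[m_1]}$. Put
\[
\Psi=e^{-i\theta}U(\phi;\mu,q),\qquad X'=\Omega^{[m_1]}\partial_\theta+\omega\,\partial_\phi,
\]
for parameters in a fixed small neighborhood of $I\times\{q\}$. Let $\T_\mu$ be the torus with parameters $(\mu,q)$. By Section \ref{sec:fd}, $(\theta,\phi,\mu,q)$ are coordinates near the two-mode tori. By Proposition \ref{prop:gal} and Cauchy's estimates, $\Psi$ is a graph satisfying \eqref{hyp}, with $a$ depending on $\epsilon_1$ and $\rho\lessapprox\delta$.

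\emph{Parts (a) and (b).} The functions \eqref{inv} keep $z$ in $\mathcal D$ as long as $\int|\dot z-X|$ is small. So (b) follows as in Theorem \ref{thm1}(a).

For (a), Proposition \ref{prop:mod} gives $\eta\lessapprox\delta(1+T)^{1/2}$ and $\int|\dot z-X|\lessapprox\delta^2(1+T)$. Because $X-X'=O(\rho)$, the functions \eqref{inv} are independent of $\phi$ up to $\tau^{-C}\rho$. They also determine $(\mu,q)$ nondegenerately. So $(\mu,q)$ changes by $\lessapprox\delta+\delta^2T$, which proves the first estimate. The phases then deviate from linear motion by $\lessapprox\delta(1+T)+\delta^2T^2$, which proves the second.

\emph{Part (c).} Suppose that the distance to $\T_\mu$ stays below $\delta^{1+\epsilon}\sqrt T$ on $[0,T]$. We show that
\begin{equation}\label{goal}
|F(\mu)|\lessapprox\delta^{1+\epsilon/8}.
\end{equation}
By Proposition \ref{prop:F}, this can happen only on a set of measure $o(1)$.

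We have $\eta\le C\delta^{1+\epsilon}\sqrt T\le C\delta^\epsilon$, and the parameters of $z(t)$ stay within $C\delta^\epsilon$ of $(\mu,q)$. Also $\cQ\lessapprox\delta\sqrt T$. Apply Lemma \ref{lem:disp} with $B=\delta^{-\epsilon/4}$ and put $y=\chi w$. In \eqref{weq}, freeze the parameters at $(\mu,q)$ and use \eqref{mod2}. This gives
\[
iy_t=Hy-\gamma(2|\Psi|^2y+\Psi^2\bar y)+\cR+g,\qquad\|g\|_{L^1_xL^2_t}\lessapprox\delta^{1+\epsilon/8}\sqrt T .
\]
Here $\Psi$ and $\cR$ are evaluated on $\T_\mu$ at the phases $\theta(t),\phi(t)$.

Let $y_j=T^{-1}\int_0^Te^{i\theta+ij\phi}y\,dt$. These functions have compact support, and $|y_j|\lessapprox\la x\ra^2\delta$. For $|j|\le2n$, multiply the equation by $T^{-1}e^{i\theta+ij\phi}$ and integrate by parts. Besides $g$, there are three errors in $L^1_x$:
\begin{itemize}
\item the boundary terms, which are at most $C\sqrt B\,\eta/T\le C\delta^{1+\epsilon}$;
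\item the term $(\dot\theta+j\dot\phi-\Omega^{[m_1]}-j\omega)y$, which contributes $\lessapprox\delta^\epsilon B^3\delta$;
\item the nonconstant harmonics of $e^{i\theta+ij\phi}\cR$, which contribute $\lessapprox\delta^{1+\epsilon}$, because $|T^{-1}\int_0^Te^{il\phi}dt|\lessapprox\delta^\epsilon$ for $l\ne0$.
\end{itemize}
So, harmonic by harmonic, $\hat y=e^{-i\theta}\sum y_je^{-ij\phi}$ solves
\[
\cL_\T\,\hat y=-\cR=-\cR'+i\,d\Psi\,k,\qquad k(\phi)=X-X',
\]
up to errors $\lessapprox\delta^{1+\epsilon/8}$ in $L^1$. Here $\cL_\T=H-df(\Psi)-iX'$, and $X'$ acts as a derivative on the torus.

We remove the term in $k$. Differentiating the definition of $\cR'$ gives, for a periodic $s(\phi)\in\R^4$,
\[
\cL_\T(d\Psi\,s)=i\,d\Psi\,(dX'\,s-\omega s')+d\cR'\,s .
\]
The matrix $dX'$ is constant on the torus and nilpotent. So we can solve $\omega s'-dX's=k-k_0$, where $k_0$ is the mean of $k$, with $|s|\lessapprox\delta$. Replacing $\hat y$ by $\hat y+d\Psi\,s$ replaces $k$ by $k_0$. The remaining term $i\,d\Psi\,k_0$ is $\lessapprox\delta r^n$ in the norm $\tn\cdot_1$.

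Let $\tilde y_j$ be the real parts of the harmonics of $\hat y+d\Psi\,s$, and put $Z_j=U_j+\tilde y_j$ for $j\in\mathbb J$. Since the $U_j$ are real,
\[
(H-\Omega^{[m_1]}-j\omega)Z_j=[f(U)+f'(U)\tilde y]_j+K_j,\qquad\tn K_1\lessapprox\delta^{1+\epsilon/8}.
\]
Now replace the bracket by $[f(U^\flat)+f'(U^\flat)Z]_j$, and $\Omega^{[m_1]}$ by $\Omega^{[m_0]}$. As in the proof of Proposition \ref{prop:F}, the terms without $\tilde y$ change by $\lessapprox\delta^{1.05}$. The terms $(f'(U)-f'(U^\flat))\tilde y$ are $\lessapprox\delta^{1.55}$. Harmonics of $\tilde y$ outside $\mathbb J$ enter with weight at most $r^{0.45n}$, so they contribute $\lessapprox\delta^{1.45}$. The change of $\Omega$ contributes $\lessapprox B^3\delta^{1.6}$. Thus $K$ still obeys the same bound.

Each $Z_j$ decays exponentially, so it equals $G(\lambda_j)$ applied to the right side. By \eqref{stab}, $\tn{Z-W}\lessapprox\delta^{1+\epsilon/8}$. Finally, $\Phi_{\rm o}(\cdot,\lambda_n)$ is bounded, so
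\[
0=\int\Phi_{\rm o}\,(H-\lambda_n)Z_n=F(\mu)+\int\Phi_{\rm o}\big([f'(U^\flat)(Z-W)]_n+K_n\big).
\]
This proves \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{thm3}}
Let $\Psi_*=\Psi_{\mu_*}$, with $\mu_*$ and $n$ as in Proposition \ref{prop:fgr}. The other asymmetric branch follows by reflection. From now on, constants may depend on $L$ and $\mu_*$.

\emph{Orbital stability.} Let $L_\pm$ now denote the linearized operators at $\Psi_*$. The two small eigenvalues of $L_-$ have sum $2\tau(1-E-N)+O(L\tau^2)$. This is positive, since $E+N\le0$ on both branches. One of them is zero, so $L_-\ge0$ with kernel spanned by $\Psi_*$.

The internal mode satisfies $L_+P=\omega Q$ and $L_-Q=\omega P$. Hence $\la L_+P,P\ra=\la L_-Q,Q\ra>0$. On the symplectic complement of $\mathcal T$ we have $P_dw=O(\tau)w$, so the Hessian ${\rm diag}(L_+,L_-)$ is coercive there too. These two subspaces are orthogonal for the Hessian. So it is coercive on the symplectic complement of $i\Psi_*,\partial_\mu\Psi_*$, and this implies orbital stability \cite{We}.

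\emph{The manifold.} By Section \ref{sec:small} and the implicit function theorem at $q=0$, the problem $(G_{n-1})$ has a solution $u_j(\mu,q^2)\in Y_{3a}$ near $(\mu_*,0)$, for some small $a>0$. With $\zeta=qe^{-i\phi}$ put
\[
\Psi=e^{-i\theta}\Big(u_0+\sum_{j=1}^{n-1}(\zeta^ju_j+\bar\zeta^ju_{-j})\Big).
\]
Let $X'$ be the field $\dot\theta=\Omega$, $\dot\mu=0$, $\dot\zeta=-i\omega\zeta$. The map $\Psi$ is smooth in $(\theta,\mu,\zeta)$, and its tangent space at $\Psi_*$ is $\mathcal T$. Moreover
\[
\cR'=-e^{-i\theta}(\zeta^n\mathcal N_n+\bar\zeta^n\mathcal N_{-n})+O(|\zeta|^{n+1}).
\]
By orbital stability, \eqref{dec} holds for all $t$, with $|\zeta|+|\mu-\mu_*|+\|w\|_{H^1}\le\eta$. Here $\eta$ is as small as we please. By \eqref{mod},
\[
|\dot z-X|\le C(|\zeta|^{n-1}+\|w\|_\loc)\|w\|_\loc .
\]

Let $J=\int_0^T|\zeta|^{2n}dt$. We apply Lemma \ref{lem:disp}, choosing first $B$ large and then $\eta$ small. At $\Psi_*$, the parts of $S$ and $P_dw$ that are linear in $w$ have coefficients $O(\tau e^{-\kappa d/2})$, uniformly in $L$. They contribute $L^C\tau\cQ$ to $\cQ$, with $C$ independent of $L$ and $a$. The remaining terms contribute $C\sqrt J+C(\eta+B^{-1})\cQ$. Hence
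\begin{equation}\label{QJ}
\cQ\le C(\eta+\sqrt J).
\end{equation}

\emph{Damping.} We claim that $J\le B\eta^2$ for every $T$. Suppose not, so that $\cQ\le C\sqrt J$. With $y=\chi w$ put
\[
y_+=J^{-1}\int_0^Te^{i\theta}\bar\zeta^ny\,dt,\qquad y_-=J^{-1}\int_0^Te^{i\theta}\zeta^ny\,dt .
\]
Average the equation for $y$ in the same way, freezing the coefficients at $\Psi_*$. The errors in $L^1_x$ are as follows.
\begin{itemize}
\item By Cauchy-Schwarz, $g_B$ and the cutoff of $\cR$ contribute $CB^{-1/2}$.
\item The freezing, modulation and quadratic terms contribute $C_B\eta$.
\item The derivative of $e^{i\theta}\bar\zeta^n$ is $i\lambda_ne^{i\theta}\bar\zeta^n$ plus a term of size $C\eta\cQ$ in $L^2_t$, and similarly for $e^{i\theta}\zeta^n$. These terms and the boundary terms contribute $C_B\eta$.
\item The nonresonant part of $\cR$ contributes $CJ^{-1}|\int_0^T\zeta^{2n}dt|\le C\eta$, after an integration by parts.
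\end{itemize}
Therefore
\[
(\cL-n\omega)\begin{pmatrix}y_+\\\bar y_-\end{pmatrix}=\begin{pmatrix}\mathcal N_n\\-\mathcal N_{-n}\end{pmatrix}+\mathsf k+K,\qquad\|K\|_{L^1}\le CB^{-1/2}+C_B\eta .
\]
The vector $\mathsf k$ comes from $\cR-\cR'=-i\,d\Psi(X-X')$ and lies in $\mathcal T$, where $\cL-n\omega$ is invertible. Subtracting $(\cL-n\omega)^{-1}\mathsf k$, we obtain an exponentially decaying solution $(Z_n,Z_{-n})$ of \eqref{block}, up to the error $K$.

The Neumann series for \eqref{block} gives $|Z_{\pm n}-u_{\pm n}|\le C\la x\ra\|K\|_{L^1}$. Pairing the first row with the bounded function $\Phi(\cdot,\lambda_n)$ gives $|F_n(\mu_*)|\le C\|K\|_{L^1}$. This is false for large $B$ and small $\eta$, so the claim holds.

By \eqref{QJ}, both $|\zeta|^{2n}$ and $\|w\|_\loc^2$ are integrable on $[0,\infty)$. Their derivatives are bounded, so they tend to zero. Since $w$ is bounded in $H^1$, it tends to zero locally uniformly. Finally, take $\partial_\alpha=\partial_\theta$ in \eqref{mod}. As $|\partial_\theta\cR|=|\cR|$, we get
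\[
\Big|\frac d{dt}\|\Psi(z(t))\|_{L^2}^2\Big|\le C\big(|\zeta|^n\|w\|_\loc+\|w\|_\loc^2\big),
\]
which is integrable. The mass is strictly monotone along the branch, so $\mu(t)$ converges. \qed

\section{Conclusion and discussion}\label{sec:concl}

The two-mode oscillations of \eqref{nls} survive for exponentially long times, and the exponent is set by the poles of the elliptic functions that solve the reduced system. Small oscillations are eventually damped.

The results fall short of the full conjecture of \cite{MW} in two ways. First, Theorems \ref{thm2}(c) and \ref{thm3} exclude exceptional parameters, and we do not know whether these occur. Second, Theorem \ref{thm2}(c) follows a solution only until it has moved a distance $\delta^\epsilon$, and the radius in Theorem \ref{thm3} is not quantified. To follow a large oscillation all the way to a ground state, one must cross many values at which a harmonic meets the edge of the continuous spectrum. There the harmonic could lock to a small, distant soliton, and our estimates do not rule this out.

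Our hypotheses on $V_0$ are also stronger than those of \cite{MW}. We have not treated delta wells, algebraically decaying wells, or wells with a zero energy resonance.

\appendix
\section{Dispersive Estimates}\label{app}

\begin{lem}\label{lem:res}
If $\lambda$ is at distance at least $c$ from $\Omega_0,\Omega_1$, the kernel of $G(\lambda)$ satisfies $|G(\lambda;x,x')|\le L^C\la x\ra$. The kernel of $G(\lambda)P_c$ satisfies this bound for all $\lambda$. If $iy_t=Hy+g$ on $[0,T]$, then
\begin{equation}\label{smooth}
\|P_cy(\cdot,x)\|_{L^2_t}\le L^C\la x\ra\big(\|y(0)\|_{L^2}+\|g\|_{L^1_xL^2_t}\big).
\end{equation}
\end{lem}

\begin{proof}
Let $\lambda=k^2$ with $\Im k\ge0$, and let $e^{\pm ikx}m_\pm$ be the Jost solutions \cite{DT}. The Volterra kernel for $m_+$ is at most $(x'-x)|V(x')|$, and its $k$ derivative is at most $(x'-x)^2|V(x')|$. Apply Gronwall's inequality on each half line, centered at the well. This gives
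\[
|m_\pm|\le L^C\big(1+(\mp x)_+\big),\qquad|\partial_km_\pm|\le L^C\la x\ra^2 .
\]
So $|G|\le L^C\la x\ra/|\mathcal W(k)|$, where the Wronskian satisfies $|\mathcal W'|\le L^C$.

The transmission coefficient $2ik/\mathcal W$ has modulus at most $1$ on the real axis and at infinity. Its only poles are $i\sqrt{-\Omega_j}$. Multiplying by the two Blaschke factors and using the maximum principle, we get $|\mathcal W|\ge c|k|$ away from the poles.

At $k=0$, near $x=0$, the function $m_+$ is the Jost solution of the right well up to a negligible error. It is therefore $b(L-x)+O(1)$, with slope $-b+o(1)$, and $b\ne0$ by the nonresonance assumption. By evenness, $|\mathcal W(0)|=2|m_+(0)m_+'(0)|\ge cL$. Together these bounds give $|\mathcal W|\ge L^{-C}$ away from the poles.

The bound for $GP_c$ near the eigenvalues follows from the maximum principle. Then \eqref{smooth} follows from Plancherel's theorem in $t$ and the spectral theorem, as in \cite{Mi}.
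\end{proof}

Let $\chi$ equal $1$ for $|x|\le2B$ and $0$ for $|x|\ge4B$, with $|\chi^{(l)}|\le CB^{-l}$.

\begin{lem}\label{lem:disp}
For $0<a\le\kappa/4$ there is $B_0=C_aL^C$ with the following property. Let $w\in C([0,T];H^1)$ solve $iw_t=Hw-f(w)+S$, with $\|w\|_{H^1}\le\eta$. Let $B\ge B_0$ and $4\gamma\eta^2B^2\le1$. Put
\[
\cQ=\eta+\|S\|_{L^1_xL^2_t}+\|P_dw\|_{L^2_{t,x}}+B^{-1}\|e^{2ad}S\|_{L^2_{t,x}} .
\]
Then
\[
\|w(\cdot,x)\|_{L^2_t}\le L^C\la x\ra^{3/2}e^{|x|/B}\cQ .
\]
Moreover $y=\chi w$ solves $iy_t=Hy+\chi S+g_B$, with
\[
\|g_B\|_{L^1_xL^2_t}\le L^CB^{-1/2}\cQ+C\eta .
\]
The constants in these two bounds do not depend on $a$, $B$ or $T$.
\end{lem}

\begin{proof}
Let $\varrho(x)=\int_0^T|w|^2dt$, $\varsigma(x)=\int_0^T|w_x|^2dt$ and $\tilde S=S+Vw$. Integrate the momentum identity over $[0,T]\times(x,\infty)$. After the usual regularization this gives
\begin{gather}
4\varsigma-\varrho''-\gamma\int_0^T|w|^4dt=\mathsf r,\label{mom}\\
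\mathsf r(x)=2\Big[\Im\int_x^\infty\bar ww_x\Big]_0^T-4\Re\int_0^T\!\!\int_x^\infty\overline{\tilde S}w_x-2\Re\int_0^T\bar w\tilde S\,dt .\notag
\end{gather}
Put $\Sigma=\|e^{2ad}S\|_{L^2_{t,x}}$ and $\Gamma=\Sigma+\|e^{-ad}w\|_{L^2_{t,x}}$, so that $\|e^{2ad}\tilde S\|_{L^2_{t,x}}\le C\Gamma$. Integrating \eqref{mom} against a smooth weight comparable to $e^{-2ad}$ gives $\|e^{-ad}w_x\|_{L^2_{t,x}}\le C_aL(\eta+\Gamma)$. Hence, if $B_0$ is large,
\[
\int_x^{x+1}|\mathsf r|\le\Theta^2:=C\eta^2+B^{-20}\Gamma^2\qquad\text{for }x\ge\sqrt B .
\]
We argue for $x>0$; the other side is the same.

Let $x_0\ge\sqrt B$ and $\tilde w=e^{-(x-x_0)/B}w$. Multiply \eqref{mom} by $e^{-2(x-x_0)/B}$ and integrate over $x>x_0$. Two integrations by parts give
\[
4\iint|\tilde w_x|^2+\varrho'(x_0)-\frac2B\varrho(x_0)-\gamma\int_0^T\Lambda\,dt\le CB\Theta^2,\qquad\Lambda=\int_{x_0}^\infty e^{2(x-x_0)/B}|\tilde w|^4dx .
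\]
As in \cite{KMM}, a further integration by parts gives $\Lambda\le2B\eta\,\Lambda^{1/2}\|\tilde w_x\|_{L^2}$. So $\gamma\Lambda\le\|\tilde w_x\|_{L^2}^2$, and
\[
\varrho'\le2B^{-1}\varrho+CB\Theta^2\qquad\text{for }x\ge\sqrt B .
\]

Let $\mathcal A=\sup_{|x|\le\sqrt B}\la x\ra^{-1}\varrho^{1/2}$, which is finite. Integrating the last inequality,
\begin{equation}\label{ext}
\varrho(x)\le Ce^{2|x|/B}\big(B\mathcal A^2+|x|B\Theta^2\big)\qquad\text{for }|x|\ge\sqrt B .
\end{equation}
In particular $\varrho^{1/2}\le C\la x\ra^{3/2}e^{|x|/B}(\mathcal A+\Theta)$ for all $x$. So $\Gamma\le\Sigma+C_aL^2(\mathcal A+\Theta)$, and therefore
\[
\Theta\le C\eta+B^{-9}(\mathcal A+\Sigma).
\]

Next, test \eqref{mom} against a bump function supported in $[B,5B]$ and use \eqref{ext}. This gives $\int_{2B}^{4B}\varsigma\le C(\mathcal A^2+B\Theta^2)$. Since $g_B=2\chi'w_x+\chi''w-\chi f(w)$ and $\gamma\eta^2\le B^{-2}$, we obtain
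\[
\|g_B\|_{L^1_xL^2_t}\le C(B^{-1/2}\mathcal A+\Theta).
\]
Finally, $\|P_d(y-w)\|_{L^2_{t,x}}\le B^{-10}\Gamma$. So \eqref{smooth} gives $\mathcal A\le L^C(\cQ+B^{-1/2}\mathcal A)$. The last term is absorbed for $B\ge B_0$, and both claims follow.
\end{proof}

\end{document}
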